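\documentclass[12pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm2}{Theorem}
\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\U}{\mathbf{U}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Hc}{\mathrm{H}_c}
\newcommand{\Rg}{\mathrm{R}\Gamma}
\newcommand{\Rgc}{\mathrm{R}\Gamma_c}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Bd}{\mathfrak{B}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\qlb}{\overline{\mathbb{Q}}_\ell}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Cohomology of Deligne-Lusztig varieties for periodic braids: Craven's formula in all types}
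\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the degree in which each unipotent character occurs in the cohomology of the Deligne-Lusztig varieties attached to $d$-split Levi subgroups, for every connected reductive group over a finite field. This proves Craven's conjectural formula. In particular we obtain all the cohomology groups for all roots of the full twist in split groups of exceptional type.
\end{abstract}

\section*{Introduction}

Let $\G$ be a connected reductive group defined over $\mathbb F_q$, with Frobenius endomorphism $F$, and let $G=\G^F$. According to the geometric form of Brou\'e's conjecture, the derived equivalence between a unipotent block of $G$ with abelian defect and its Brauer correspondent should come from a Deligne-Lusztig variety. The relevant varieties were singled out by Brou\'e-Michel \cite{BM} and Digne-Michel \cite{DM14}. Each is attached to a $d$-split Levi subgroup $\L$ and a slope $\nu=k/d$. When $\L$ is a torus and $k=1$, it is the variety $\X(w)$ of a $d$-th root of the full twist $\bpi$. The alternating sum of the cohomology groups is the subject of \cite{BMM}. The problem is to find the groups themselves.

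Craven \cite{Cr1}, \cite[Conjecture 1.3]{Cr2} proposed an answer. Let $D_\chi$ be the degree polynomial of a unipotent character $\chi$, with valuation $a_\chi$ and degree $A_\chi$. For a polynomial $f$, let $z_\nu(f)$ be the sum, over the real numbers $s$ with $-\nu<s<\nu$, of the multiplicity of $e^{2\pi \mathrm{i} s}$ as a root of $f$. Put
\[\pi_\nu(\chi)=\nu(a_\chi+A_\chi)+\tfrac12 z_\nu(D_\chi).\]
The conjecture says that cohomological degrees are differences of values of $\pi_\nu$.

The cohomology has been computed for Coxeter elements \cite{Lu76}, in rank $2$ \cite{DMR}, in some further cases in \cite{DM06}, and for $\bpi$ and split groups of type $A$ \cite{Du2,BDR}. Dudas \cite{Du1} treated $d=8,9,14,24$ in types $F_4,E_6,E_7,E_8$ respectively, for the principal series and the cuspidal characters. Eteve \cite{Et1} has recently proved that the cohomology groups are pairwise disjoint for suitable roots of $\bpi$ and for certain parabolic varieties. Disjointness does not say in which degree a character lies. We settle that question.

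\begin{thm2}
Let $\Y$ be a Deligne-Lusztig variety of slope $\nu>0$ with Levi subgroup $\L$, as defined in \S\ref{var}. Let $\chi$ and $\lambda$ be unipotent characters of $G$ and $L$. If $\chi$ occurs in $\Hc^i(\Y,\qlb)\otimes_L\lambda$, then
\[i=2\dim \Y-\pi_\nu(\chi)+\pi_\nu(\lambda).\]
\end{thm2}

\noindent Hence the virtual character determines every cohomology group. There is no condition on $q$ or $\nu$, and $\G$ need not be split. Suzuki and Ree groups are not considered.

The proof rests on Morse theory on the building of $\G$, for the angle between a point $y$ and $F(y)$. On a single apartment this is the function used by He and Nie \cite{HN}. The locus where the angle vanishes carries the complex of Deligne and Lusztig \cite{DL} which realizes Alvis-Curtis duality. The other critical loci turn out to be the varieties of the theorem, for all slopes at once. Each critical level contributes in an interval of degrees of known length, and all the contributions have to cancel. The formula of \cite{BDR} for translation by $\bpi$ leaves only one way for this to happen. This gives the sum of the degrees of $\chi$ and of its Alvis-Curtis dual. Their difference comes from Koszul duality, which we use through the generic unipotent representations of Eteve \cite{Et2}.

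\section{Tools for computing the cohomology}

Cohomology has coefficients in $\qlb$. Varieties are considered up to universal homeomorphism, and weights refer to a sufficiently divisible power of $F$. We write $H=\mathbf H^F$. Let $W$ be the Weyl group, $N$ the number of positive roots and $B^+$ the braid monoid. On the cocharacters of an $F$-stable torus, $F$ acts as $q\phi$ with $\phi$ of finite order. For $\bb\in B^+$, the virtual character $R_\bb$ of the Deligne-Lusztig variety $\X(\bb)$ depends only on the image of $\bb$ in $W$.

Fix a $\phi$-stable subspace $V$ of the real cocharacter space which contains the coroots, with an inner product invariant under $W$ and $\phi$. Levi subgroups inherit the same $V$. For a unipotent character $\chi$ put
\begin{equation}\label{molien}
f_\chi(t)=\frac1{|W|}\sum_{w\in W}\frac{\langle\chi,R_w\rangle}{\det_V(1-tw\phi)}=\frac{D_\chi(t)}{O_G(t)}.
\end{equation}
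Here $O_G$ is the order polynomial, up to a sign, a power of $t$ and a factor coming from the centre. The function $f_\chi$ has no zero in $\mathbb C^\times$, and its poles are roots of unity. Let $r_s(\chi)$ be the order of its pole at $e^{2\pi\mathrm i s}$, and set
\[e_\nu(\chi)=\sum_{-\nu<s<\nu}r_s(\chi),\qquad c_\chi=N-a_\chi-A_\chi,\]
\[\rho_\chi=\sum_{0<s\le1}r_s(\chi)=N+\dim V-A_\chi+a_\chi.\]
Let $\chi^\dagger$ be the complex conjugate of the irreducible character which is Alvis-Curtis dual to $\chi$. Then $\langle\chi^\dagger,R_w\rangle=\pm(-1)^{\ell(w)}\langle\chi,R_w\rangle$ and $D_{\chi^\dagger}(t)=\pm t^ND_\chi(t^{-1})$. So $\dagger$ preserves $r_s$, $e_\nu$ and $\rho$, and changes the sign of $c$.

We shall use the following known results.
\begin{itemize}
\item[\bf(F1)] $\Hc^i(\X(\bb))=0$ for $i<\ell(\bb)$ \cite[3.3.22]{DMR}. Call $w\in W$ \emph{minimal for} $\chi$ if it has minimal length among the elements such that $\chi$ occurs in $\Hc^\bullet(\X(w))$. Then $\chi$ does not occur in the boundary of the smooth compactification of $\X(w)$. By Poincar\'e duality it occurs only in degree $\ell(w)$, with weight $\ell(w)$.
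\item[\bf(F2)] The multiplicities of $\chi$ in $\Hc^i(\X(\bb))$ and $\Hc^{i+4N-2A_\chi}(\X(\bpi\bb))$ are equal. This is \cite[Theorem B]{BDR}, whose proof applies to every $\bb\in B^+$.
\item[\bf(F3)] Let $P_\chi(\bb)=\sum_{i,j}(-1)^i\langle\chi,\gr^W_j\Hc^i(\X(\bb))\rangle v^j$. Then $P_\chi(\bb)$ is a linear combination of the Hecke algebra characters $\mathrm{Tr}(T_\bb\phi,\widetilde E_v)$, with coefficients independent of $\bb$ and $v$, where $E$ runs over the $\phi$-stable characters in the family of $\chi$ \cite[3.8, 4.23]{Lu84}. On these, $T_{\bpi}$ acts by $v^{2(N+c_\chi)}$ \cite{BM}.
\item[\bf(F4)] If $\G$ is simple, distinct unipotent characters with the same multiplicities in all the $R_w$ are Galois conjugate, and their character field is cyclic over $\mathbb Q$. This is read off Lusztig's classification; see \cite[\S6]{DM90} and \cite[\S4.5]{GM}.
\end{itemize}

\subsection{The varieties}\label{var}

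Let $\nu\geq0$ and $\zeta=e^{2\pi\mathrm i\nu}$. Let $x$ be a complex cocharacter of an $F$-stable torus with $\phi x=\zeta x$, and let $\L=C_\G(x)$. If $\zeta$ has order $d$, these are exactly the $d$-split Levi subgroups. Put
\[y(t)=\mathrm{Re}(e^{2\pi\mathrm i\nu t}x),\]
and let $\P_t$ be the parabolic subgroup defined by $y(t)$. Then $F(\P_t)=\P_{t+1}$. For $\nu>0$, the group $\P_t$ has Levi subgroup $\L$ except at a discrete set of \emph{wall times}. For $\nu=0$ we take $x$ real.

Choose $t_0<\dots<t_m=t_0+1$ which are not wall times, with $\nu(t_j-t_{j-1})\le\frac12$. Let $\U_j$ be the unipotent radical of $\P_{t_j}$. The \emph{variety of slope $\nu$} is
\[\Y(x)=\{(g_0\U_0,\dots,g_m\U_m)\mid g_{j-1}^{-1}g_j\in\U_{j-1}\U_j,\ \ g_m\U_m=F(g_0\U_0)\}.\]
It is smooth of dimension $l=2\nu(N-N_L)$ and has an action of $G\times L$. It is unchanged by refining the subdivision or moving $t_0$, hence by multiplying $x$ by an element of $\mathbb C^\times$. For $\nu\le\frac12$ one can take $m=1$, and $\Y(x)$ is the usual variety defining Lusztig induction. We normalize by
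\[\R_x\lambda=\Rgc(\Y(x))[l]\otimes_L\lambda,\qquad\text{with weights lowered by } l.\]

We recall the standard transitivity properties (see \cite{DM14}). If $z$ is a vector of the same kind for $\L$, then $\R_x\R_z\simeq\R_{x+\varepsilon z}$ for small $\varepsilon>0$. Next, let $\B_\L$ be an $F$-stable Borel subgroup of $\L$. The successive relative positions of the Borel subgroups $\B_\L\U_j$ define a braid $\bb_\nu$ of length $l$, and
\begin{equation}\label{trans}
\Y(x)\times_L\X_\L(\beta)\simeq\X(\beta\bb_\nu)\qquad\text{for }\beta\in B_L^+.
\end{equation}
The element $\bb_\nu\phi$ normalizes $B_L^+$ and induces on it the action of $F$. Since $\bb_\nu$ is the class of a rotation of $x$ through the angle $2\pi\nu$, we have
\begin{equation}\label{periodic}
\bb_{\nu+1}=\bpi\bpi_L^{-1}\bb_\nu,\qquad(\bb_\nu\phi)^n=(\bpi\bpi_L^{-1})^{\nu n}\quad\text{for $n$ sufficiently divisible}.
\end{equation}
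A unipotent character can occur in $\R_x\lambda$ only if $\lambda$ is unipotent. By \eqref{trans} and (F1), $\R_x\lambda$ then lies in degrees $\geq0$. From now on all characters are unipotent.

\subsection{The building}

Each maximal torus $\mathbf S$ has a copy $V_{\mathbf S}$ of $V$, and $y\in V_{\mathbf S}$ defines a parabolic subgroup $\P_y$ with unipotent radical $\U_y$. The \emph{vector building} $\Bd(\G)$ is the union of the $V_{\mathbf S}$, where $y$ is identified with $gy$ for $g\in\P_y$. A point $y$ is determined by $\P_y$ and by its conjugate $v$ in the dominant chamber $V^+$.

Any two points $y,y'$ lie in a common $V_{\mathbf S}$. This defines $\langle y,y'\rangle$, the sum $y+y'$, and the image $\gr_y y'$ of $y'$ in the building of $\L_y=\P_y/\U_y$. For small $\xi\in\Bd(\L_y)$, the point $y+\xi\in\Bd(\G)$ is well defined. We need two standard facts.
\begin{itemize}
\item[\bf(B1)] The number $\langle y,y'\rangle$ can only increase when $(\P_y,\P_{y'})$ specializes. In particular $\langle\gr_\xi a,\gr_\xi b\rangle\geq\langle a,b\rangle$.
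\item[\bf(B2)] Suppose that $a$ and $b$ are \emph{opposite}, that is, $b=-a$ in some $V_{\mathbf S}$. Let $\L=\P_a\cap\P_b$. Then $\langle\xi,a\rangle+\langle\xi,b\rangle\le0$, with equality if and only if $\xi\in\Bd(\L)$.
\end{itemize}

\subsection{Cuspidal pairs}

Fix $\nu>0$. A character $\mu$ of $L$ is \emph{$\nu$-cuspidal} if it occurs in no $\R_z\lambda$ with $z$ non-central in $\L$. By transitivity every $\chi$ occurs in some $\R_x\mu$ with $\mu$ $\nu$-cuspidal. We then call $(x,\mu)$ a \emph{cuspidal pair of} $\chi$.

We need disjointness for all slopes and all cuspidal pairs, so we give a proof. It uses a decomposition into pieces as in \cite{Du3}, and a positivity argument similar in spirit to that of \cite{Et1}.

\begin{lem}\label{mackey}
Let $\L=C_\G(x)$ and $\L'=C_\G(x')$, with $\dim\L'\le\dim\L$. Let $\mu$ be a $\nu$-cuspidal character of $L$, and let $M=\Rgc(\X_{\L'}(\beta))$ with $\beta\in B_{L'}^+$. Then $\mathrm{RHom}_G(\R_{x'}M,\R_x\mu)$ has a finite filtration with graded pieces $\mathrm{RHom}_{L'}(M,{}^g\mu)$, where $g$ runs over $\{g\in G\mid{}^g\L=\L'\}/L$.
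\end{lem}

\begin{proof}
After rotating $x'$, we may assume that $y(t)$ and $y'(t)$ have no wall time in common. Write $\beta\bb'_\nu$ as a product of simple reflections, and let $\iota:\X'\to\overline\X{}'$ be the corresponding smooth compactification of $\X(\beta\bb'_\nu)$. By Poincar\'e duality our complex is, up to a shift,
\[\Rgc\big((\Y(x)\times\overline\X{}')/G,\ \qlb\boxtimes \mathrm R\iota_*\qlb\big)\otimes_L\mu.\]
List the steps of $\beta$ first, and the other steps in the order of time. A point of $\Y(x)\times\overline\X{}'$ becomes a sequence $(g_j\U_j,\B_j)_{0\le j\le n}$ whose last term is the image of the first by $F$. Each step either crosses one wall time of $y$, or moves $\B_j$ along a projective line of some type $s$. The complex $\mathrm R\iota_*\qlb$ is the product of the costandard kernels $\nabla_s$ of the latter steps.

Put $\P_j=\L\U_j$, and stratify by the relative positions of the pairs $({}^{g_j}\P_j,\B_j)$. The term $(g_j\U_j,\B_j)$ determines a Borel subgroup of $\L$. For a fixed relative position, the stack of such terms modulo $\G$ is a gerbe over the flag variety of $\L$, under a connected unipotent group. So the contribution of a stratum is obtained by pushing each step forward to an $\L$-equivariant kernel on that flag variety, convolving these kernels, and taking cohomology on the graph of $F$.

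In a maximal torus of ${}^{g_j}\P_j\cap\B_j$ we place $x$ by means of $g_j$. We place $x'$ so that its coordinates with respect to $\B_j$ are those it has in the gallery defining $\bb_\nu'$. The Wronskian
\[Z_j=\langle\dot y,y'\rangle-\langle y,\dot y'\rangle\]
is independent of $t$, because $y$ and $y'$ have the same frequency. It is constant on each stratum, and $Z_n=Z_0$. We examine how it changes.

\emph{A wall time of $y$.} The term $\langle y,\dot y'\rangle$ does not change. The vectors $\pm\dot y$ give opposite points $p^\pm$ of $\Bd(\L_y)$, with common Levi subgroup $\L$. With $\xi=\gr_yy'$ we get $Z_j-Z_{j-1}=\langle p^+,\xi\rangle+\langle p^-,\xi\rangle\le0$. By (B2), equality means $\xi\in\Bd(\L)$. In that case the step changes neither the parabolic subgroup of $\L$ defined by $y'$, nor the image of $x'$ in its Levi quotient.

\emph{A step of type $s$, with $\alpha_s(y)=0$.} Then $Z_j=Z_{j-1}$, and the step gives the costandard kernel of a simple reflection of $\L$.

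\emph{A step of type $s$, with $\alpha_s(y)\ne0$.} The projective line is the union of a point, where $\alpha_s(y)>0$, and an affine line. Passing from one to the other preserves $Z$ and gives a shift of the identity kernel. Staying in the affine line gives zero, since $\Rgc(\mathbb A^1,\mathrm Rj_*\qlb)=0$ for $j:\mathbb G_m\hookrightarrow\mathbb A^1$. Staying at the point replaces $\dot y'$ by $s\dot y'$. For a step of $\beta$ this changes nothing. For a step of $\bb'_\nu$ we have $\alpha_s(\dot y')<0$, and $Z$ strictly decreases.

Thus $Z_j$ is constant on every stratum which contributes. On such a stratum, $x'$ defines a $\zeta$-eigenvector $z$ for $\L$, and the steps of $\bb'_\nu$ give the costandard kernels along the braid $\bb''_\nu$ of $(\L,z)$. All the other kernels preserve the parabolic subgroup of $\L$ defined by $z$ at the current time. So the contribution is an iterated extension of shifts of complexes $\mathrm{RHom}_L(\Rgc(\X_\L(\beta''\bb''_\nu)),\mu)$, with $\beta''$ a braid of $C_\L(z)$. By \eqref{trans} it vanishes unless $z$ is central in $\L$.

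If $z$ is central, the assumption on dimensions shows that the relative position identifies $\L$ with $\L'$. These strata are indexed by the elements $g$ of the statement. Each contributes $\Rg(\X_\L(\beta))[-2\delta]\otimes_L\mu$, where $\delta$ is its relative dimension over $\overline\X_\L(\beta)$. This dimension is the number of times at which one of the products $\alpha(y)\alpha(y')$, for $\alpha$ up to sign, passes from positive to negative. There are $2l$ sign changes in a period, and as many in each direction. So $\delta=l$, which is the shift claimed.
\end{proof}

\begin{prop}\label{cusp}
Let $(x,\mu)$ be a cuspidal pair of $\chi$, with Levi subgroup $\L$.
\begin{itemize}
\item[$\mathrm{(i)}$] $\chi$ occurs in $\R_x\mu$ in a single degree $d_\nu(\chi)$. This degree, the class of $\L$, the length of the elements minimal for $\mu$, and $D_\mu$ up to a scalar, do not depend on the pair.
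\item[$\mathrm{(ii)}$] The multiplicity of $\zeta$ as an eigenvalue of $\phi$ on the central part $V^{W_L}$ is $r_\nu(\chi)$.
\item[$\mathrm{(iii)}$] Replacing $\nu$ by $\nu+1$ preserves $\L$, that length, and $D_\mu$ up to a scalar. So does replacing $\chi$ by $\chi^\dagger$, except that $D_\mu$ becomes $D_{\mu^\dagger}$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that $\mu,\mu'$ are $\nu$-cuspidal and that $\R_x\mu$ and $\R_{x'}\mu'$ have a common constituent. This condition is symmetric, so by Lemma \ref{mackey} we may assume $\L=\L'$. Take for $\beta$ an element minimal for $\mu'$. By symmetry we may assume that it is no longer than those minimal for $\mu$. By (F1), the lengths are equal and $\mathrm{RHom}_G(\R_{x'}\mu',\R_x\mu)$ lies in degree $0$.

If $\lambda$ is not $\nu$-cuspidal, it comes from a smaller Levi subgroup, so $\R_{x'}\lambda$ and $\R_x\mu$ are disjoint. Taking Euler characteristics in Lemma \ref{mackey} and using \eqref{molien}, we get
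\[\sum_{\mu'}\dim\Hom_G(\R_{x'}\mu',\R_x\mu)\,D_{\mu'}=|N_G(\L)/L|\,D_\mu .\]
Consider the non-negative symmetric matrix of these dimensions, indexed by the pairs $(x,\mu)$ and $(x',\mu)$ with $\mu$ $\nu$-cuspidal. For all $t$, the vectors $(D_\mu(t))$ lie in the same eigenspace of this matrix, and for $t=q$ the vector is positive. By the Perron-Frobenius theorem the $D_\mu$ are proportional on each irreducible block. This proves (i).

For (ii) we argue as in \cite{BMM}. Let $r$ be the multiplicity in question. By (i),
\begin{equation}\label{unif}
\langle\chi,R_{w\bb_\nu}\rangle=\pm\sum_\mu m_\mu\langle\mu,R^L_w\rangle\qquad(w\in W_L),
\end{equation}
where the $m_\mu\geq0$ are not all zero. Suppose $\langle\chi,R_u\rangle\neq0$, and let $x'$ be generic in the $\zeta$-eigenspace of $u\phi$. By \eqref{trans}, $\chi$ occurs in some $\R_{x'}\lambda$, so $C_\G(x')$ contains a conjugate of $\L$. Hence that eigenspace has dimension at most $r$, with equality exactly when $C_\G(x')$ is conjugate to $\L$.

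By \eqref{unif}, the terms of \eqref{molien} for which equality holds add up to a non-zero multiple of $f_\mu$. The pole of $f_\mu$ at $\zeta$ has order at most $r$, by the same bound. It has order at least $r$, since $f_\mu$ is $\det_{V^{W_L}}(1-t\phi)^{-1}$ times a function without zeros in $\mathbb C^\times$. This proves (ii). We have also recovered $\L$, and by \eqref{unif} the length and $D_\mu$, from $\zeta$ and the numbers $\langle\chi,R_u\rangle$. This gives (iii).
\end{proof}

We may therefore put $e^\circ_\nu(\chi)=e_\nu(\mu)$. For $\nu=0$ the proposition holds by Harish-Chandra theory, with $d_0(\chi)=0$.

\subsection{Weights and the full twist}

\begin{prop}\label{weight}
If $\chi$ occurs in $\R_x\lambda$, it occurs only in degree $d_\nu(\chi)-d_\nu(\lambda)$, with weight $2\nu(c_\chi-c_\lambda)$. Moreover, for $\nu\ge0$ and a cuspidal pair $(x,\mu)$ of $\chi$,
\begin{equation}\label{twist}
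d_{\nu+1}(\chi)=d_\nu(\chi)+2(N-A_\chi)-2(N_L-A_\mu).
\end{equation}
\end{prop}

\begin{proof}
A cuspidal pair of $\lambda$ gives one of $\chi$ by transitivity. This yields the degree, and reduces the statement on weights to a cuspidal pair. Let $m_\mu(v)$ be the weight polynomial of the multiplicity space of $\chi$ in $\Hc^\bullet(\Y(x))\otimes_L\mu$. By \eqref{trans},
\[P_\chi(\beta\bb_\nu)=\pm\sum_\mu m_\mu(v)P_\mu(\beta).\]
Restrict the representations in (F3) to the Hecke algebra of $W_L$. By \eqref{periodic}, $T_{\bb_\nu}\phi$ acts on the multiplicity space of a constituent $E'$ as $v^{l+2\nu(c_\chi-c_{E'})}$ times an operator of finite order. By linear independence of characters, only the $E'$ with $c_{E'}=c_\mu$ survive in the sum. Hence
\[\sum_\mu m_\mu(v)P_\mu(\beta)=v^{l+2\nu(c_\chi-c_\mu)}\sum_\mu m_\mu(1)P_\mu(\beta).\]
Take for $\beta$ an element $w$ minimal for the given $\mu$. All the $P_{\mu'}(w)$ in the sum are then non-negative multiples of $(-v)^{\ell(w)}$. So $m_\mu(v)$ is a monomial of the required degree.

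With the same $w$, the character $\chi$ occurs in $\Hc^\bullet(\X(w\bb_\nu))$ only in degree $\ell(w)+l+d_\nu(\chi)$. Apply (F2), for $\G$ and for $\L$, to the two sides of $\bpi w\bb_\nu=\bpi_Lw\,\bb_{\nu+1}$. This gives \eqref{twist}.
\end{proof}

\subsection{Koszul duality}

\begin{prop}\label{koszul}
If $(x,\mu)$ is a cuspidal pair of $\chi$, then $d_\nu(\chi)-d_\nu(\chi^\dagger)=2\nu(c_\chi-c_\mu)$.
\end{prop}

\begin{proof}
We may assume that $\G$ is adjoint. We compare the two realizations of the category $\mathcal S$ of Soergel bimodules which are exchanged by Koszul duality \cite{BY}. Let $\Lambda=\mathbb Q[t^{\pm1},O_G(t)^{-1}]$. Eteve \cite{Et2} considers the categorical trace of $\mathcal S_\Lambda$ twisted by $\phi$ and by the dilation of ratio $t$. Let $E$ be the endomorphism algebra of the image in this trace of an additive generator of $\mathcal S$. He proves that $E$ lies in degree $0$, is finite and projective over $\Lambda$, commutes with base change, and is semisimple over $\mathbb Q(t)$.

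Eteve completes the polynomial ring $R$ over which the bimodules are defined. Over $\Lambda$ this makes no difference: each $1-tw\phi$ is invertible, so the graded pieces of the Bruhat filtration of $E$ involve only fibres at the origin of $\mathrm{Spec}\,R$.

An $E$-module is in particular an additive functor on $\mathcal S$. It can therefore be applied to the Rouquier complex $\mathcal F_\bb$ of $\bb\in B^+$, which is the tensor product of the complexes $[B_s\to R]$ placed in degrees $0$ and $1$. We use two specializations.

\emph{At $t=q$.} Here $\mathcal S$ is realized by free-monodromic tilting sheaves. The trace is the derived category of unipotent representations of $G$, and $\mathcal F_\bb$ is sent to $\Rgc(\X(\bb))[\ell(\bb)]$ \cite{Et2}. As $E$ lies in degree $0$, each character $\psi$ occurs in the image of $\mathcal S$ in a single degree, and by (F1) this degree is $0$. So $E|_{t=q}$ is semisimple, with simple modules $\Psi_\psi$ over $\qlb$, and
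\[\mathrm H^k(\Psi_\psi(\mathcal F_\bb))=\Hom_G\big(\psi,\Hc^{k+\ell(\bb)}(\X(\bb))\big).\]

\emph{At $t=q^{-1}$.} By \cite{HL}, the constructible derived category of $\B\backslash\G/\B$ is obtained, as a monoidal $\infty$-category, from complexes of graded Soergel bimodules by identifying the internal shift with the cohomological shift. The functor $F^*$ preserves pure objects, so it is determined by its action on $\mathcal S$. This action is the twist with $t=q^{-1}$, because $R$ is now generated by characters rather than cocharacters. Traces commute with the regrading. By \cite[Theorem 4.97]{Zh}, the trace is again the derived category of unipotent representations, and a Bott-Samelson bimodule is sent to the cohomology of the corresponding smooth compactification.

So $E|_{t=q^{-1}}$ is semisimple, and its simple modules $\Phi_\chi$ are the multiplicity spaces of the characters $\chi$ in these cohomology groups. As $E$ is evenly graded, the degrees in $\Phi_\chi$ have constant parity. The complex $\Phi_\chi(\mathcal F_\bb)$ is the first page of the weight spectral sequence of $\X(\bb)$, so
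\[\mathrm H^k(\Phi_\chi(\mathcal F_\bb))=\bigoplus_j\Hom_G\big(\chi,\gr^W_j\Hc^{k+j}(\X(\bb))\big).\]

At both points the simple modules lift to the completed local ring, and give all the simple modules over an algebraic closure of $\qlb(t)$. So for each $\chi$ there is a $\psi$ such that $\Phi_\chi$ and $\Psi_\psi$ have the same generic fibre. Comparing Euler characteristics, we see that $\psi$ and $\chi^\dagger$ have the same multiplicities in all the $R_w$.

We claim that two such characters have the same multiplicity in every $\Hc^i(\X(\bb))$. By the K\"unneth formula we may assume that $\G$ is simple. The graded algebra $E|_{t=q^{-1}}$ is defined over $\mathbb Q$. So the list of these multiplicities, for all characters with given values of $\langle-,R_w\rangle$, is independent of $\ell$. By (F4) we can choose $\ell$ inert in their character field. The characters are then conjugate over $\mathbb Q_\ell$, over which the cohomology is defined. The claim follows.

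Now take $\bb=w\bb_\nu$ with $w$ minimal for $\mu$. By Proposition \ref{weight}, the cohomology of $\Phi_\chi(\mathcal F_\bb)$ is non-zero and lies in degree $d_\nu(\chi)-2\nu(c_\chi-c_\mu)$. By the claim and Proposition \ref{cusp}(iii), that of $\Psi_\psi(\mathcal F_\bb)$ lies in degree $d_\nu(\chi^\dagger)$. By semicontinuity, each of these is the unique degree in which the generic fibre has cohomology.
\end{proof}

\section{Morse theory on the building}

Fix $m\geq1$. In this section $F$ also denotes the endomorphism
\[(g_0,\dots,g_{m-1})\longmapsto(g_1,\dots,g_{m-1},F(g_0))\]
of $\G^m$, whose group of fixed points is $G$. Let $\La(g)=g^{-1}F(g)$ be its Lang map. Let $\Bd=\Bd(\G^m)$, with dominant chamber $\mathcal C=(V^+)^m$. The map $F$ acts on $\Bd$ by an isometry.

\subsection{The complexes $K_\nu$}

The fibre of $\Bd$ over $v\in\mathcal C$ is a flag variety $\mathcal P_v$. We give $\Bd$ the quotient topology from the product of $\mathcal C$ with the full flag variety, the latter having the Zariski topology. All subsets considered will be finite unions of products of a semialgebraic subset of a face with a constructible subset of $\mathcal P_v$.

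By a \emph{complex on} $\Bd$ we mean a family of complexes $\mathcal E_v$ on the $\mathcal P_v$, constant along the cells of a semialgebraic triangulation of $\mathcal C$, with compatible maps $\mathrm{pr}^*\mathcal E_v\to\mathcal E_{v'}$ when $v$ is in the closure of the cell of $v'$. In other words it is a complex of sheaves on a finite diagram of projective varieties. It can be restricted to a locally closed subset and extended by zero. Taking cohomology along the $\mathcal P_v$ gives a constructible complex on $\mathcal C$, and then $\Rgc$ on $\mathcal C$ defines $\Rgc$ on $\Bd$. Excision and proper base change hold, since they hold in each of the two directions.

For a variety $Z$, let $\mathrm H_\bullet(Z)=\Rgc(Z,\omega_Z)$ be its homology complex. Let $\mathcal E$ be the complex on $\Bd$ with stalks
\[\mathcal E_y=\mathrm H_\bullet(\La^{-1}(\U_y)).\]
Its transition maps come from the inclusions $\U_y\subset\U_{y'}$. The group $G\times G$ acts by $(g,y)\mapsto(\gamma g\gamma'^{-1},\gamma'y)$. Write $K(\Sigma)=\Rgc(\Sigma,\mathcal E)$. When $\Sigma$ is $G$-stable we keep only the part which is unipotent for both factors.

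For $0\le\nu\le m/2$ put $\theta=2\pi\nu/m$, and
\[Q_\nu(y)=\langle y,Fy\rangle-\cos\theta\,|y|^2,\qquad K_\nu=K(\{Q_\nu\geq0\}).\]
The set $\{Q_\nu\geq0\}$ is closed by (B1). Once the face and the relative position of $\P_y$ and $F(\P_y)$ are fixed, $Q_\nu$ is a polynomial in $v$. By semialgebraic triviality, and since a half-open interval has no compactly supported cohomology, $K_\nu$ is piecewise constant and right continuous in $\nu$. Denote its left limit by $K_{\nu^-}$. We have distinguished triangles
\begin{equation}\label{triangle}
C_\nu\longrightarrow K_\nu\longrightarrow K_{\nu^-}\rightsquigarrow
\end{equation}

\begin{lem}\label{centre}
Write $V=V'\oplus\mathfrak z$, where $V'$ is spanned by the coroots and $\mathfrak z$ is central.
\begin{itemize}
\item[$\mathrm{(i)}$] Passing from $V'$ to $V$ shifts $K_{\nu^-}$ by $[-e]$, where $e=z_\nu(\det_{\mathfrak z}(1-t\phi))$.
\item[$\mathrm{(ii)}$] If $\mathfrak z=0$, then $K_0\simeq\bigoplus_\chi\chi\boxtimes\chi^\dagger[-r_0(\chi)]$, and it has weight $0$.
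\end{itemize}
\end{lem}

\begin{proof}
(i) For a slope slightly less than $\nu$, the form on $\mathfrak z^m$ is non-degenerate, say $|z_+|^2-|z_-|^2$, with $e$ positive squares. The complex $\mathcal E$ is constant along $\mathfrak z^m$. The set $\{|z_+|^2-|z_-|^2\geq-s\}$ projects properly onto $\{|z_+|^2\geq-s\}$, and the fibres are balls. The latter set is $\mathbb R^e$ if $s\geq0$, and has no compactly supported cohomology if $s<0$.

(ii) The set $\{Q_0\geq0\}$ is $\{y=Fy\}$, and on it $\mathcal E_y=\qlb[G/U_y]$. So $K_0$ is the complex of \cite{DL}, applied to the regular representation. The main theorem of \cite{DL} says that this complex sends an irreducible representation to its Alvis-Curtis dual, placed in the degree equal to the split corank of its cuspidal support.
\end{proof}

\subsection{Critical points}

\begin{prop}\label{jump}
Assume $\mathfrak z=0$ and $0<\nu\le m/2$. Then $C_\nu=\Rgc(\mathcal C\smallsetminus0,\varphi)$ for a conic constructible complex $\varphi$. Each stalk $\varphi_v$ has a finite filtration with graded pieces
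\[(\R_x\boxtimes\R_x)(K^{\L}_{\nu^-}),\qquad \L=C_\G(x)\neq\G,\]
compatibly with weights. If $\nu<m/2$, then $x$ runs over the fibre at $v$ of a semialgebraic map to $\mathcal C$ from
\[\mathcal X=\{x\in V_{\mathbb C}\smallsetminus0\mid\zeta x\in W\phi x\}/W.\]
\end{prop}

The proof occupies this subsection. Write $Q=Q_\nu$. Let $\mathcal K$ be the complex on $(\mathcal C\smallsetminus0)\times\mathbb R$ whose stalk at $(v,s)$ is the cohomology of $\mathcal E$ on $\mathcal P_v\cap\{Q\geq s\}$. Let $\varphi=(\Rg_{s\le0}\mathcal K)|_{s=0}$ be its complex of vanishing cycles. It is conic because $Q$ is homogeneous. Vanishing cycles commute with cohomology on the unit sphere of $\mathcal C$, which is compact. This gives $C_\nu=\Rgc(\mathcal C\smallsetminus0,\varphi)$.

By proper base change $\varphi_v=\Rg(\mathcal P_v,\mathcal M)$, where $\mathcal M$ has stalks
\[\mathcal M_y=K\big(\{y+\xi\mid\xi\in\Bd(\L_y),\ |\xi|\le\eta,\ 0\le Q(y+\xi)<\varepsilon\}\big),\qquad0<\varepsilon\ll\eta\ll1.\]
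This vanishes unless $Q(y)=0$, which we now assume. In $\Bd(\L_y)$ put
\[a=\gr_y(Fy)-\cos\theta\,y,\qquad b=\gr_y(F^{-1}y)-\cos\theta\,y.\]
Then $|a|=|b|=\sin\theta\,|y|$, and
\begin{equation}\label{linear}
Q(y+\xi)=\langle\xi,a\rangle+\langle\xi,b\rangle+O(|\xi|^2).
\end{equation}
We say that $y$ is \emph{critical} if $a$ and $b$ are opposite. In that case let $\mathbf M=\P_a\cap\P_b\subset\L_y$.

\begin{lem}\label{absorb}
Let $\U\subset\U'$ be connected unipotent subgroups, and let $\mathbf N\subset\U'$ be an affine space containing $1$. Assume either that multiplication $\U\times\mathbf N\to\U'$ is an isomorphism and $\mathbf N\subset F(\U)$, or that $\mathbf N\times\U\to\U'$ is an isomorphism and $F(\mathbf N)\subset\U$. Then $\La^{-1}(\U)\hookrightarrow\La^{-1}(\U')$ induces an isomorphism on homology.
\end{lem}

\begin{proof}
The map $(g,n)\mapsto gF^{-1}(n)$ in the first case, and $(g,n)\mapsto gn^{-1}$ in the second, identifies $\La^{-1}(\U)\times\mathbf N$ with $\La^{-1}(\U')$.
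\end{proof}

\begin{lem}\label{flow}
If $y$ is not critical, then $\mathcal M_y=0$. If $y$ is critical, then $\mathcal M_y$ is unchanged when $\xi$ is restricted to the closed subset $\Bd(\mathbf M)$.
\end{lem}

\begin{proof}
We may assume $a\ne0$, and we move in the direction $a$. To $\xi$ attach the parabolic subgroup $\P=\P_{\xi+\tau a}$ of $\L_y$, for small $\tau>0$. The image $u=\gr_\P a$ of $a$ in its Levi quotient is central. Let $\sigma$ be the open face of $\P$. The points $\xi$ which give $\P$ form the half-open face
\[\sigma_u=\{\xi\in\overline\sigma\mid\xi+\tau u\in\sigma\text{ for small }\tau>0\}.\]
Thus $\Bd(\L_y)$ is the disjoint union of sets $O\times\sigma_u$, with $O$ a $\P_a$-orbit of such subgroups $\P$. These sets are the steps of a filtration by closed subsets. Indeed, filter first by the Bruhat order on the shortest element giving the relative position of $\P_a$ and $\P_\xi$, which determines $u$. Then filter by the set of simple roots which vanish on both $u$ and $\xi$.

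The complex $\mathcal E$ is constant along $\sigma_u$. To see this, choose a maximal torus in $\P_{y+\xi}\cap F(\P_y)$. The group $\U_{y+\xi+\tau a}$ is obtained from $\U_{y+\xi}$ by adding root subgroups contained in $F(\U_y)\subset F(\U_{y+\xi})$, so Lemma \ref{absorb} applies.

Stratify $O$ so that on each stratum $Q(y+\xi)$ is a fixed polynomial $h$ on $\overline\sigma$. By \eqref{linear}, the derivative of $h$ at $0$ in the direction $u$ is
\[|a|^2+\langle\gr_\P a,\gr_\P b\rangle\geq0.\]
Suppose it is positive. Near $0$, take as coordinates $h$ and linear forms vanishing on $u$, and compute the vanishing cycles of this stratum in a small box for these coordinates. A line parallel to $u$ meets $\sigma_u\cap\{0\le h<\varepsilon\}$ in the empty set or in an interval $[\tau_0,\tau_1)$. So the stratum contributes zero.

Suppose the derivative is zero. Then $\gr_\P b=-\gr_\P a$. By (B1), $a$ and $b$ are opposite. By (B2), $\overline\sigma\subset\Bd(\mathbf M)$. Finally $\Bd(\mathbf M)$ is a union of half-open faces, since it is closed and stable under translation by $a$. So its complement contributes zero.
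\end{proof}

\begin{proof}[End of the proof of Proposition \ref{jump}]
Let $y$ be critical, and let $\P^+\subset\P_y$ be the preimage of $\P_a$, with unipotent radical $\U^+$. The unipotent radical of $\P_y\cap F(\P_y)$ maps onto $\U_a\times F(\U_b)$. So $\P_y\cap F(\P_y)$ has a Levi subgroup which maps isomorphically onto both $\mathbf M$ and $F(\mathbf M)$. It is a common Levi subgroup of $\P^+$ and $F(\P^+)$, and through it $F$ becomes an endomorphism $F'$ of $\mathbf M$. Computing in an apartment of this Levi subgroup, we find
\begin{equation}\label{quadratic}
Q(y+\xi)=\langle\xi,F'\xi\rangle-\cos\theta\,|\xi|^2\qquad\text{for }\xi\in\Bd(\mathbf M).
\end{equation}

Put $\tilde x=y-\mathrm ia/\sin\theta$, or $\tilde x=y$ if $\theta=\pi$. The centralizer of $\tilde x$ is $\mathbf M$. Since $F'$ sends $\cos\theta\,y-a$ to $y$, and $y$ to $\cos\theta\,y+a$, we have $F'\tilde x=e^{\mathrm i\theta}\tilde x$. Up to $W^m$, therefore, $\tilde x=(x,e^{\mathrm i\theta}x,\dots,e^{(m-1)\mathrm i\theta}x)$ with $x$ as in \S\ref{var}. Its class is determined by $v$ and the relative position of $\P_y$ and $F(\P_y)$, so finitely many classes lie over each $v$.

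Fix such a class, and let $\L=C_\G(x)$. Let $\P^0=\L^m\U^0$ be the product of the groups $\P_t$ of \S\ref{var}, taken just after the times $t=j/m$ for $0\le j<m$. The pair $(\P^+,F(\P^+))$ is in the same relative position as $(\P^0,F(\P^0))$. So $\P^+={}^h\P^0$ for some $h\in\La^{-1}(\U^0)$. Conversely, each such $h$ gives the critical point $h\cdot\mathrm{Re}\,\tilde x$. The variety $\La^{-1}(\U^0)$ is an affine space bundle over $\Y(x)$, and the critical points of this class form the variety $\Y(x)/L$.

It remains to identify $\mathcal M$ on this variety. For $\xi\in\Bd(\mathbf M)$, let $\U_\xi^{\mathbf M}$ be the corresponding unipotent subgroup of $\mathbf M$. Consider the inclusions
\[\U_{y+\xi}\ \supset\ \U_y\U_\xi^{\mathbf M}\ \subset\ \U^+\U_\xi^{\mathbf M}.\]
The one on the right adds root subgroups of $\U_a$. The one on the left adds root subgroups of $\U_a$, and then of $\U_b$. These lift to $F(\U_y)$ and $F^{-1}(\U_y)$ respectively. By Lemma \ref{absorb} we may replace $\mathcal E_{y+\xi}$ by $\mathrm H_\bullet(\La^{-1}(\U^+\U_\xi^{\mathbf M}))$, in families over $y$ and $\xi$.

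Now pull back to $h\in\La^{-1}(\U^0)$. Conjugation by $h$ identifies $(\mathbf M,F')$ with $(\L^m,F)$. The map $g\mapsto gh$ identifies $\La^{-1}(\U^+\U_\xi^{\mathbf M})$ with
\[\La^{-1}(\U^0\U_\xi^{\L^m})\simeq\La^{-1}(\U^0)\times_L\La_{\L^m}^{-1}(\U_\xi^{\L^m}).\]
So the family becomes constant. The function \eqref{quadratic} is homogeneous. Its vanishing cycles at $\xi=0$ are thus the fibre of the map from the stalk at $0$ to the cohomology of the part of the unit sphere where it is at least $\varepsilon$. This fibre is also the compactly supported cohomology of the closed cone over that part. Hence the pull-back of $\mathcal M$ is constant, with unipotent part $\mathrm H_\bullet(\Y(x))\otimes_LK^\L_{\nu^-}$. It descends to $\Y(x)/L$ through the second action of $L$ on $K^\L_{\nu^-}$. As $\mathrm H_\bullet(\Y(x))=\Rgc(\Y(x))[2l](l)$, its compactly supported cohomology is $(\R_x\boxtimes\R_x)(K^\L_{\nu^-})$.
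\end{proof}

\subsection{Vanishing in low degrees}

\begin{prop}\label{low}
If $V\neq0$ and $0<\nu\le m/2$, then $K_{\nu^-}$ lies in degrees $\geq2\nu-1$.
\end{prop}

\begin{proof}
If $\mathfrak z\neq0$, the integer $e$ of Lemma \ref{centre} is at least $2\nu-1$. If $V=0$, the complex lies in degree $0$. So it is enough to treat the case $\mathfrak z=0$, which we do by induction on the semisimple rank.

We start with $K_{m/2}=K(\Bd)$. It is a summand of $\Rgc(\G^m,\La^*\mathcal D^{\boxtimes m})$, where $\mathcal D$ is the complex on $\G$ obtained by integrating $\omega_{\U_y}$ over $\Bd(\G)$. A face of $V^+$ of dimension $j$ and type $\P$ contributes $\mathcal D_\P[-j]$ to $\mathcal D$. Here $\mathcal D_\P$ is the direct image of the constant perverse sheaf under the semismall map $\G\times_\P\U_\P\to\G$, so it is perverse.

The face $0$ gives the simple perverse sheaf supported at $1$. Its map to $\mathcal D_\P$, for $\P$ maximal, is non-zero, because on global sections it is the unit $\qlb\to\mathrm H^\bullet(\G/\P)$. So $\mathcal D$ lies in perverse degrees $\geq1$. The map $\La$ is \'etale and $\G^m$ is affine. By Artin's theorem, $K_{m/2}$ lies in degrees $\geq m$.

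By induction and Proposition \ref{jump}, the stalks of $\varphi$ lie in degrees $\geq2\nu-1$. Since $\varphi$ is conic, $C_\nu$ lies in degrees $\geq2\nu$. The result follows from \eqref{triangle}, by descending from $\nu=m/2$.
\end{proof}

\section{The cohomological degrees}

\subsection{Proof of the main theorem}

\begin{thm}\label{sum}
Let $\nu>0$.
\begin{itemize}
\item[$\mathrm{(i)}$] For every $\chi$ we have $d_\nu(\chi)+d_\nu(\chi^\dagger)=e_\nu(\chi)-e^\circ_\nu(\chi)$.
\item[$\mathrm{(ii)}$] For $m$ large enough, $K_{\nu^-}\simeq\bigoplus_\chi\chi\boxtimes\chi^\dagger[-e_\nu(\chi)]$, and it has weight $0$.
\end{itemize}
\end{thm}

\begin{proof}
We use induction on the semisimple rank. By Lemma \ref{centre} we may assume that $V\neq0$ is spanned by the coroots. Statement (i) is trivial if $r_\nu(\chi)=0$, since $\chi$ is then $\nu$-cuspidal.

To treat a given range of slopes and degrees, we choose a slope $\nu_1$ much larger than that range. We then take $m$ so large that (ii) holds for all proper Levi subgroups, at the finitely many slopes below $\nu_1$ for which $\mathcal X\ne\emptyset$. The triangles \eqref{triangle} give a spectral sequence starting from the cohomology of $K_0$ and of the $C_\nu$ with $\nu<\nu_1$. Its differentials raise the degree by $1$, preserve weights and strictly increase $\nu$. By Proposition \ref{low}, it converges to zero in degrees less than $2\nu_1-1$. We write $C_\nu(\chi,\chi')$ for the multiplicity space of $\chi\boxtimes\chi'$ in $C_\nu$.

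\medskip
\noindent\emph{Step 1: one critical level.} The $(\chi,\chi')$-part of $\varphi_v$ comes from pairs $(x,\lambda)$ such that $\chi$ occurs in $\R_x\lambda$ and $\chi'$ occurs in $\R_x\lambda^\dagger$. If such a pair exists, Proposition \ref{cusp} shows that $\chi$, $\lambda$ and $\chi'$ have the same $r_\nu$ and the same $e_\nu^\circ$. By Proposition \ref{weight} and induction, the pair contributes with weight $2\nu(c_\chi+c_{\chi'})$, in degree
\begin{align*}
n_\nu&=d_\nu(\chi)-d_\nu(\lambda)+d_\nu(\chi')-d_\nu(\lambda^\dagger)+e_\nu(\lambda)\\
&=d_\nu(\chi)+d_\nu(\chi')+e^\circ_\nu(\chi).
\end{align*}
We take the last expression as the definition of $n_\nu$. It is non-negative and independent of $x$, $\lambda$ and $m$.

The group $C_\G(x)$ contains the Levi subgroup of a cuspidal pair of $\chi$. By Proposition \ref{cusp}(ii), the points $x$ which contribute form a subset of $\mathcal X$ of real dimension at most $2r_\nu(\chi)$. Since $\varphi$ is conic,
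\begin{equation}\label{range}
C_\nu(\chi,\chi')\ \text{ lies in degrees }\ n_\nu+1,\dots,n_\nu+2r_\nu(\chi).
\end{equation}
Moreover $C_\nu(\chi,\chi')$ has Euler characteristic $0$. Indeed, the contribution of $x$ is invariant under the circle group, which acts on $\mathcal X$ without fixed points.

\medskip
\noindent\emph{Step 2: the intervals form a tiling.} Take $\chi'=\chi^\dagger$, and write $r_\nu=r_\nu(\chi)$ and $\rho=\rho_\chi$. For $r_\nu>0$, let $I_\nu$ be the open interval $(n_\nu,n_\nu+2r_\nu)$. We have $N-A_{\chi^\dagger}=a_\chi$ and $e_{\nu+1}(\mu)=e_\nu(\mu)+2\rho_\mu$. So \eqref{twist} gives
\begin{equation}\label{period}
n_{\nu+1}=n_\nu+2\rho.
\end{equation}
If $r_0>0$, then $d_0=0$ and $e_1(\mu)=2\rho_\mu-r_0$ give in the same way $I_1=2\rho+(-r_0,r_0)$.

By Step 1, the Poincar\'e polynomial of $C_\nu(\chi,\chi^\dagger)$ is $(1+h)p_\nu(h)$, where $p_\nu$ involves only exponents in $I_\nu$. By the Morse inequalities, the power series
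\[\frac{h^{r_0}}{1+h}+\sum_{0<\nu<\nu_1}p_\nu(h)\]
has non-negative coefficients in degrees less than $2\nu_1-1$. The first term has coefficient $-1$ in degrees $r_0+1,r_0+3,\dots$ As $\nu_1$ is arbitrary, each of these integers lies in some $I_\nu$.

Modulo $2\rho$, these integers form $\rho$ classes. The interval $I_\nu$ meets at most $r_\nu$ of the classes, and fewer unless $n_\nu\equiv r_0\pmod 2$. But $\sum_{0<\nu\le1}r_\nu=\rho$. By \eqref{period}, the intervals $I_\nu$ with $0<\nu\le1$ must therefore tile $\mathbb R/2\rho\mathbb Z$, with endpoints congruent to $r_0$ modulo $2$. So the $I_\nu$ with $\nu>0$ are pairwise disjoint, and disjoint from $(-r_0,r_0)$. Since $n_\nu\geq0$, they tile $[r_0,\infty)$.

\medskip
\noindent\emph{Step 3: the order of the intervals.} By \eqref{range} and Step 2, the complexes $K_0(\chi,\chi^\dagger)$ and $C_\nu(\chi,\chi^\dagger)$ occupy disjoint ranges of degrees. So a differential can only go from the top degree of one range to the bottom degree of the next. Everything must cancel. Hence these differentials are isomorphisms, and there is no cohomology in the other degrees.

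By Step 1, the top and bottom groups of each $C_\nu(\chi,\chi^\dagger)$ have the same dimension. Starting from $K_0(\chi,\chi^\dagger)$, which has dimension $1$, we see that they all have dimension $1$. Since differentials increase $\nu$, the intervals $I_\nu$ follow one another in the order of $\nu$. Therefore
\[n_\nu=r_0+2\sum_{0<s<\nu}r_s=e_\nu(\chi).\]
This proves (i). It also shows that for every $\nu>0$, the space $K_{\nu^-}(\chi,\chi^\dagger)$ has dimension $1$, degree $e_\nu(\chi)$ and weight $0$. Together with Proposition \ref{koszul}, statement (i) gives
\begin{equation}\label{degree}
d_\nu(\chi)=\tfrac12\big(e_\nu(\chi)-e_\nu(\mu)\big)+\nu(c_\chi-c_\mu).
\end{equation}

\medskip
\noindent\emph{Step 4: the other components.} Let $\chi'\ne\chi^\dagger$, so that $K_0(\chi,\chi')=0$. Call \emph{level} the degree minus half the weight. Put $s_\nu=\frac12(e_\nu(\chi)+e_\nu(\chi'))$. By \eqref{range} and \eqref{degree}, a non-zero $C_\nu(\chi,\chi')$ is pure and has levels among $s_\nu+1,\dots,s_\nu+2r_\nu$. Here $r_\nu=r_\nu(\chi)=r_\nu(\chi')$, so $s_{\nu'}\geq s_\nu+2r_\nu$ for all $\nu'>\nu$.

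Suppose that $C_\nu(\chi,\chi')\neq0$ for some slope in the given range, and take the smallest such $\nu$. Its classes must be killed by differentials to larger slopes, and these raise the level by $1$. So it is concentrated in its top degree. This contradicts the vanishing of its Euler characteristic, and (ii) follows.
\end{proof}

\begin{proof}[Proof of the theorem of the introduction]
By Proposition \ref{weight} and \eqref{degree}, $\chi$ occurs in $\Hc^i(\Y)\otimes_L\lambda$ only for
\[i=l+\tfrac12\big(e_\nu(\chi)-e_\nu(\lambda)\big)+\nu(c_\chi-c_\lambda).\]
We have $e_\nu(\chi)=z_\nu(O_G)-z_\nu(D_\chi)$, and similarly for $\lambda$. So $i=i_0-\pi_\nu(\chi)+\pi_\nu(\lambda)$, where $i_0$ does not depend on $\chi$ or $\lambda$. For the trivial characters, $\pi_\nu$ vanishes and $i=2l$. Hence $i_0=2l$.
\end{proof}

Craven's definition also counts the roots of argument exactly $2\pi\nu$. This does not affect $\pi_\nu(\chi)-\pi_\nu(\lambda)$. Indeed $r_\nu(\chi)=r_\nu(\lambda)$, and $O_G/O_L$ does not vanish at $\zeta$, so $D_\chi$ and $D_\lambda$ vanish to the same order at $\zeta$.

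\subsection{Roots of the full twist}

Suppose that $\G$ is split and that $d\geq2$ is a regular number. For $x$ regular, $\bb_{1/d}$ is a $d$-th root of $\bpi$. All such roots are conjugate in the braid group \cite{Be}, and conjugate elements give the same cohomology \cite[Theorem A]{BDR}.

\begin{cor}
Let $\G$ be split, and let $w\in W$ be a $d$-th root of $\bpi$ in the braid group. Then for every $i$,
\[\Hc^i(\X(w),\qlb)\ \simeq\bigoplus_{\chi\,:\ \pi_{1/d}(\chi)=2\ell(w)-i}\chi^{\oplus|\langle\chi,R_w\rangle|}.\]
\end{cor}

For the four varieties of \cite{Du1} this gives the whole cohomology, without the assumptions made there on the intermediate Harish-Chandra series. It applies equally to the longer elements. For example, the cuspidal character $E_8[\mathrm i]$ has degree \cite{Ca}
\[\tfrac14q^{16}\Phi_1^8\Phi_2^8\Phi_3^4\Phi_5^2\Phi_6^4\Phi_7\Phi_9\Phi_{10}^2\Phi_{14}\Phi_{15}\Phi_{18}\Phi_{30},\]
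and it occurs in the following degrees. The column $d=24$ agrees with \cite{Du1}.

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}\hline
$d$&24&20&12&8&4\\\hline
$\ell(w)$&10&12&20&30&60\\\hline
$i$&10&13&22&34&68\\\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small

\bibitem{Be} D. Bessis, Finite complex reflection arrangements are $K(\pi,1)$, \emph{Ann. of Math.} 181 (2015).

\bibitem{BY} R. Bezrukavnikov and Z. Yun, On Koszul duality for Kac-Moody groups, \emph{Represent. Theory} 17 (2013).

\bibitem{BDR} C. Bonnaf\'e, O. Dudas and R. Rouquier, Translation by the full twist and Deligne-Lusztig varieties, arXiv:1810.09403.

\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, Generic blocks of finite reductive groups, \emph{Ast\'erisque} 212 (1993).

\bibitem{BM} M. Brou\'e and J. Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne-Lusztig associ\'ees, \emph{Progr. Math.} 141 (1997).

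\bibitem{Ca} R. Carter, \emph{Finite groups of Lie type}, Wiley, 1985.

\bibitem{Cr1} D. Craven, On the cohomology of Deligne-Lusztig varieties, arXiv:1107.1871.

\bibitem{Cr2} D. Craven, Perverse equivalences and Brou\'e's conjecture II: the cyclic case, arXiv:1207.0116.

\bibitem{DL} P. Deligne and G. Lusztig, Duality for representations of a reductive group over a finite field, \emph{J. Algebra} 74 (1982).

\bibitem{DM90} F. Digne and J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, \emph{Ast\'erisque} 181--182 (1990).

\bibitem{DM06} F. Digne and J. Michel, Endomorphisms of Deligne-Lusztig varieties, \emph{Nagoya Math. J.} 183 (2006).

\bibitem{DM14} F. Digne and J. Michel, Parabolic Deligne-Lusztig varieties, \emph{Adv. Math.} 257 (2014).

\bibitem{DMR} F. Digne, J. Michel and R. Rouquier, Cohomologie des vari\'et\'es de Deligne-Lusztig, \emph{Adv. Math.} 209 (2007).

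\bibitem{Du1} O. Dudas, Cohomology of Deligne-Lusztig varieties for short-length regular elements in exceptional groups, arXiv:1112.5377.

\bibitem{Du2} O. Dudas, Cohomology of Deligne-Lusztig varieties for groups of type $A$, arXiv:1112.5383.

\bibitem{Du3} O. Dudas, Quotient of Deligne-Lusztig varieties, \emph{J. Algebra} 381 (2013).

\bibitem{Et1} A. Eteve, On the Brou\'e-Digne-Michel conjectures: disjointness of the cohomology groups, arXiv:2611.16017.

\bibitem{Et2} A. Eteve, Generic unipotent representations of finite reductive groups, arXiv:2611.16014.

\bibitem{GM} M. Geck and G. Malle, \emph{The character theory of finite groups of Lie type}, Cambridge University Press, 2020.

\bibitem{HN} X. He and S. Nie, Minimal length elements of finite Coxeter groups, \emph{Duke Math. J.} 161 (2012).

\bibitem{HL} Q. P. Ho and P. Li, Revisiting mixed geometry, arXiv:2202.04833.

\bibitem{Lu76} G. Lusztig, Coxeter orbits and eigenspaces of Frobenius, \emph{Invent. Math.} 38 (1976).

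\bibitem{Lu84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Princeton University Press, 1984.

\bibitem{Zh} X. Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.

\end{thebibliography}

\end{document}
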